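\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
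\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\red}{\mathrm{red}}

\title[Curves of compound $A$ singularities]{Smoothing Calabi--Yau threefolds\\
with curves of compound $A$ singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32 (primary); 14B07, 14D15, 32S30 (secondary)}
\keywords{Calabi--Yau threefolds, smoothing, non-isolated singularities,
periods, reflections}

\begin{document}

\begin{abstract}
We extend the smoothing criteria of Friedman and Wuebben to projective
Calabi--Yau threefolds with non-isolated singularities. Besides del Pezzo
cones and isolated rational hypersurface points, we allow every singularity
$xy=f(z,w)$ with $f\ne0$, so the singular curves may be reducible, singular
and of any genus. The threefold is smoothable if and only if some relation
among link classes passes an explicit finite test, which proceeds by
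reflections in rational curves of the singular locus. No
$\QQ$-factoriality, positivity or unobstructedness is assumed. The proof
replaces each connected singular curve by a divisor on a symplectic surface
and realizes the reflections by flops.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Whether a nodal Calabi--Yau threefold can be smoothed is decided by linear
algebra: one needs a homological relation that involves the exceptional curve
of every node. This is Friedman's criterion \cite{F}. Wuebben \cite{W} proved
a criterion of the same kind when anticanonical cones over del Pezzo surfaces
of degree at least five are also present.

Both results concern isolated singularities. A birational contraction of a
Calabi--Yau threefold can also contract divisors to curves, and then a further
difficulty appears. Deformations along a compact singular curve can be
obstructed even when every point of the curve is a hypersurface singularity
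\cite{G3}. We give a necessary and sufficient criterion that includes this
situation, for arbitrary compound $A$ singularities.

\subsection{The smoothing criterion}\label{sec:statement}
Throughout, $X$ is a connected normal projective complex threefold with
$\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$, and $\Sigma=\Sing X$. We assume
that each point of $\Sigma$ is one of the following.
\begin{enumerate}
\item[(a)] A \emph{$cA$ point} $xy=f(z,w)$, where $f\neq0$ may have multiple
factors.
\item[(b)] An isolated rational hypersurface singularity.
\item[(c)] The anticanonical cone over a smooth del Pezzo surface.
\end{enumerate}
Choose a finite set $P\subset\Sigma$ that meets every irreducible component of
$\Sigma$, and outside which $X$ is locally $xy=z^n$. With $L_p$ the link of
$X$ at $p$, the \emph{relation space} is
\[
 K=\ker\Bigl\{\bigoplus_{p\in P}H_2(L_p;\QQ)\longrightarrow
 H_2(X\setminus P;\QQ)\Bigr\}.
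\]
Equivalently, $\kappa=(\kappa_p)$ lies in $K$ when $\sum_p\kappa_p\cdot G=0$
for every Weil divisor $G$ on $X$. We now define when $\kappa$ is
\emph{admissible} at a connected component of $\Sigma$.

\subsubsection*{Isolated points that are not $cA$}
At a point of type (b), or a cone of degree at most four, every class is
admissible. At the cone over $\PP^2$ or $\mathbb F_1$ none is. For the other
surfaces $S$ we use the conditions of \cite{W}, where
$H_2(L_p;\QQ)=K_S^\perp$ and $h,e_i$ is the usual marking.
\begin{itemize}
\item Quadric: $\kappa_p\ne0$.
\item Degree seven: $\kappa_p$ is a nonzero multiple of $e_1-e_2$.
\item Degree six: $\kappa_p$ is a nonzero multiple of $h-e_1-e_2-e_3$, or
$\kappa_p=\sum\mu_ie_i$ with $\mu_1\mu_2\mu_3\ne0$.
\item Degree five: $\kappa_p$ pairs nontrivially with all five conic classes.
\end{itemize}

\subsubsection*{Components consisting of $cA$ points}
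Let $Z$ be such a component; it is a point or a curve. At $p\in P\cap Z$
factor $f=\prod f_b^{n_b}$ over the \emph{branches} $b$ of $\{f=0\}$, and put
\[
 G_b=\{x=f_b=0\},\qquad m_b=n_b\,(\kappa_p\cdot G_b).
\]
The numbers $m_b$ identify $H_2(L_p;\QQ)$ with $\{\sum_bm_b=0\}$. Branches with
$n_b\ge2$ are the branches of the irreducible curves $C\subset Z$, and their
multiplicity $n_C$ depends only on $C$. Branches with $n_b=1$ are called
\emph{legs}. Form the cycle
\[
 D=\sum_{C\subset Z}n_CC+\sum_{\text{legs}}b .
\]
Distinct components are intersected by adding the local intersection numbers
$(b\cdot b')$ in the $(z,w)$-planes, and we set $C^2=2p_a(C)-2$.

Interchanging $x$ and $y$ changes the sign of every $m_b$. So $m_b$ takes
values in a rank-one local system $\OO$ on $Z$ with monodromy $\pm1$. Along a
curve with $n_C\geq3$ it is defined by the two linear factors of the quadratic
part of the equation. If $n_C=2$, take $\OO$ trivial on $C\setminus P$ and
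attach it at the points of $P$ in any way.

If $D\cdot C<0$, then $C$ is a smooth rational curve with $n_C>0$. Put
$\lambda_C=n_C^{-1}\sum_{b\subset C}m_b$. There are two \emph{moves}
$(D,m)\mapsto(D^+,m^+)$ at $C$.
\begin{enumerate}
\item[(R)] \emph{Reflection}, allowed if $\lambda_C\ne0$ and
$n_C+D\cdot C\ge0$:
\[
 D^+=D+(D\cdot C)C,\qquad
 m_b^+=m_b+n_b(b\cdot C)\lambda_C\quad(b\not\subset C).
\]
On the branches of $C$, the rule $\sum_bm_b^+=0$ at each point fixes $m^+$.
\item[(S)] \emph{Subtraction}, allowed if $\lambda_C=0$ and $D\cdot C=-2$:
here $D^+=D-C$ and $m^+=m$.
\end{enumerate}
Each move lowers $D$, and multiplicities $0$ and $1$ can then occur on
compact curves. We call $D$ \emph{nef} if $D\cdot C\ge0$ for all $C\subset Z$.

An \emph{elliptic cycle} is a connected primitive effective cycle $E$
supported on $Z$ with $E\cdot C=0$ for each of its components $C$. It is
\emph{twisted} if $\OO|_E$ is nontrivial. A \emph{tail} of $D$ is an elliptic
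cycle near which $D=rE+R$, where $r\ge2$ and $R$ is a smooth branch with
$R\cdot E=1$.

\begin{definition}\label{def:adm}
The class $\kappa$ is admissible at $Z$ if a sequence of moves takes $(D,m)$
to a pair with $D$ nef that satisfies the following conditions.
\begin{enumerate}
\item[(T0)] $m_b=0$ whenever $n_b=0$.
\item[(T1)] $m_b\ne0$ on the two branches at each ordinary node of the scheme
$D$.
\item[(T2)] $m_R\ne0$ for each tail $rE+R$ with $E$ untwisted or $r=2$.
\item[(T3)] If a connected component of $D$ is $rE$, with $E$ a twisted
elliptic cycle and $r$ odd, then $m_b\ne0$ on the two branches at each node
of $E$.
\end{enumerate}
\end{definition}

\begin{mainthm}[smoothing criterion]\label{thm:main}
The threefold $X$ has a one-parameter smoothing if and only if $K$ contains a
vector that is admissible at every connected component of $\Sing X$.
\end{mainthm}

There are finitely many sequences of moves, and each imposes finitely many
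rational linear equations and inequations on $K$. So the criterion is a finite
test. For nodes and cones of degree at least five it is
\cite[Thm.~4.7]{W}. The proof also gives a statement free of combinatorics;
its terms are defined in Section~\ref{sec:periods}.

\begin{mainthm}[local-to-global principle]\label{thm:local}
The threefold $X$ is smoothable if and only if its germ along $\Sing X$,
together with the volume form, has a formal smoothing whose period lies in
$K\otimes\CC[[t]]$. If $X$ is $\QQ$-factorial, the condition on the period is
automatic.
\end{mainthm}

\subsection{A single singular curve}
One curve already shows the new features.

\begin{maincor}\label{cor:curve}
Suppose $Z=C$ is a smooth curve of genus $g$ with $\OO$ trivial, along which
$X$ is $xy=z^n$ except at $N$ points of type $xy=z^nw$. Let $m_1,\dots,m_N$ be
the coordinates on the branches of $C$ at these points, and let
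$\lambda=\frac1n\sum m_i$. The admissible classes are as follows.
\begin{center}\upshape
\begin{tabular}{lll}
\toprule
genus & number of points & admissible classes\\
\midrule
$g\ge2$ & any & all\\
$g=1$ & $N\ne1$ & all\\
$g=1$ & $N=1$ & $m_1\ne0$\\
$g=0$ & $N\ge2n$ & all\\
$g=0$ & $n+2\le N<2n$ & $\lambda\ne0$\\
$g=0$ & $N=n+1$ & $\lambda\ne0$ and $m_i\ne\lambda$ for all $i$\\
$g=0$ & $N=n$ & $m_1=\dots=m_n\ne0$\\
$g=0$ & $N<n$ & none\\
\bottomrule
\end{tabular}
\end{center}
When $g=0$ and $N=2n-2$ one must add all classes with $\lambda=0$, except the
zero class if $n=2$. In particular, if $X$ is $\QQ$-factorial and $\Sing X=C$,
then $X$ is smoothable if and only if $g\ge1$ or $N\ge n$.
\end{maincor}

Section~\ref{sec:example} gives a hypersurface in a $\PP^3$-bundle with $g=0$
and $n=N=3$. It is smoothable, while the general member of its linear system
is not.

\subsection{Scope and earlier work}
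For isolated hypersurface singularities, the smoothing theorems of
Namikawa--Steenbrink \cite{NS}, Gross \cite{G1} and Friedman--Laza \cite{FL}
show that only the nodes impose conditions. Imagi \cite{I} treats
$\QQ$-factorial threefolds with isolated canonical singularities whose local
bases have dense smoothing loci. We claim nothing new about isolated points:
their local theory is quoted from \cite{FL,NS,W}.

The closest result on singular curves is due to Gross \cite[Thm.~0.4]{G2}. If
a primitive contraction of a smooth Calabi--Yau threefold takes a divisor $S$
to a curve, then the image is smoothable unless the curve is rational and
$S^3\in\{7,8\}$. This agrees with the last assertion of
Corollary~\ref{cor:curve} for $n=2$, where $S^3=8-N$ if $g=0$. Namikawa
\cite{N} smooths certain other threefolds with non-isolated singularities.
Theorem~\ref{thm:main} is an equivalence, allows arbitrary configurations and
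multiplicities, and does not assume $\QQ$-factoriality or a smooth crepant
resolution.

One would like a criterion for all canonical singularities, and we do not
obtain one. The surface model used below needs a quadratic part of rank at
least two along the singular curves. Curves through $cD$, $cE$ or non-cDV
points are not covered, and neither are general isolated canonical points.

\subsection{The geometric argument}
A deformation of a neighbourhood of $\Sigma$ has a period, the cohomology class
of its volume form. If the period lies in $K$, the deformation extends to $X$
order by order, after corrections from a restricted class
(Section~\ref{sec:periods}). The idea of working modulo this class comes from
\cite{NS,FL}. We then need local smoothings that survive all such corrections.

In Section~\ref{sec:surface} we realize $D$ as a divisor on a germ of a
symplectic surface. For conic bundles this is the familiar relation with
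spectral curves \cite{DDDHP,KS}. The threefold need not be a conic bundle near
$Z$, but the discrepancy is Hamiltonian and causes no obstruction. The move (R)
is then a flop in the total space of the deformed surface.
Section~\ref{sec:nef} treats nef divisors by the connectedness methods of
\cite{SD,CFHR}, and Section~\ref{sec:proof} completes the proofs.

The shape of the test is modelled on Crawley-Boevey's criterion for simple
representations of deformed preprojective algebras \cite{CB}, where
reflections and elliptic tails also appear. The table in
Corollary~\ref{cor:curve} is what the gauge theory of \cite{KMP,APS} leads one
to expect. Neither analogy is used in the proofs.

\section{Periods and extension from the singular locus}\label{sec:periods}

\subsection{The analytic setting}
Put $U=X\setminus\Sigma$ and $A_k=\CC[t]/(t^{k+1})$, and fix a volume form
$\Omega$ on $X$. Let $V$ be the analytic germ of $X$ along $\Sigma$, let $V_Z$
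be the germ along a connected component $Z$, and let $B_p$ be a small conical
neighbourhood of $p$.

A \emph{deformation} is flat over $A_k$ and is always equipped with a relative
volume form lifting $\Omega$. First-order deformations $v$ act transitively on
the extensions $\cV$ of a given deformation from $A_k$ to $A_{k+1}$; we write
the action as $\cV+t^{k+1}v$. A compatible sequence over all $A_k$ is a
\emph{formal smoothing} if each of its complete local rings becomes regular
when $t$ is inverted.

The volume form of a deformation of $V$ has a de Rham class in
$H^3(V\setminus\Sigma;A_k)$. The space $X\setminus P$ is an oriented rational
homology manifold, in which $\Sigma\setminus P$ has real codimension four. Hence
\[
 H_2(L_p)=H^3(B_p\setminus p)\subset H^3(B_p\setminus\Sigma).
\]
The deformation has \emph{period} $(\kappa_p)\in\bigoplus_pH_2(L_p;A_k)$ if the
class restricts to $\kappa_p$ for each $p\in P$. Every deformation has a
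period: this is clear at isolated points, and is Lemma~\ref{lem:m}(d) at the
others.

\begin{lemma}\label{lem:top}
The class of the volume form extends from $V\setminus\Sigma$ to $U$ if and
only if the period lies in $K\otimes A_k$.
\end{lemma}

\begin{proof}
By duality, $K$ is the image of $H^3(X\setminus P)\to\bigoplus_pH^3(L_p)$.
There is a Gysin sequence
\[
 0\to H^3(X\setminus P)\to H^3(U)\to H^0(\Sigma\setminus P),
\]
and likewise for $V$ and $B_p$. Every component of $\Sigma\setminus P$ meets
some $B_p$. So the given class lies in $H^3(V\setminus P)$, and any extension
to $U$ lies in $H^3(X\setminus P)$. Finally
$H^3(V\setminus P)=\bigoplus_pH^3(L_p)$, since up to homotopy $V\setminus P$ is
obtained from the links by attaching cells of dimension at most two.
\end{proof}

Let $\pi\colon Y\to X$ be a projective resolution that is an isomorphism over
$U$, with $\Gamma=\pi^{-1}(\Sigma)$ a simple normal crossing divisor. As $X$ is
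canonical and $H^2(\cO_X)=0$, the extension theorem of \cite{GKKP} gives
$H^0(\Omega^2_Y(\log\Gamma))=H^0(\Omega_Y^2)=0$. So
$H^2(X\setminus P;\QQ)=H^2(U;\QQ)$ is pure of type $(1,1)$ and is spanned by
Weil divisors. This gives the second description of $K$ in the introduction.
In particular, $K$ is the whole direct sum if $X$ is $\QQ$-factorial.

\subsection{The extension step}
Put $W=R^1\pi_*\Omega_Y^2(\log\Gamma)(-\Gamma)$. Contraction with $\Omega$
identifies vector fields and $2$-forms on $U$. We call a first-order
deformation of $V$ \emph{inessential} if its period is zero and, for every
$p\in\Sigma$, its class in $H^1(B_p\setminus\Sigma,\Omega^2)$ comes from $W_p$.

\begin{proposition}\label{prop:extend}
Let $\cX$ be a deformation of $X$ over $A_k$. Let $\cV$ extend $\cX|_V$ to
$A_{k+1}$, with period in $K\otimes A_{k+1}$. Then, for some inessential $v$,
the deformation $\cV+t^{k+1}v$ is the restriction of an extension of $\cX$.
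\end{proposition}

\begin{proof}
On $U$, extensions of $\cX$ exist locally and are locally isomorphic. Their
automorphisms are the divergence-free vector fields, that is, the closed
$2$-forms. So the obstruction to an extension inducing $\cV$ is a class
\[
 o\in H^2_c(U,\Omega^2_{\mathrm{cl}})=\HH^4_c(U,\Omega^{\ge2}).
\]
Adding $t^{k+1}v$ to $\cV$ changes $o$ by the coboundary of
$v|_{V\setminus\Sigma}\in\HH^3(V\setminus\Sigma,\Omega^{\ge2})$.

We first show that $o$ maps to zero in $H^4_c(U;\CC)$. Cover $U$ by
$V\setminus\Sigma$ and by small open sets away from $\Sigma$. Choose extensions
on these sets, using $\cV$ on the first, and volume-preserving isomorphisms on
the overlaps. Embed $\cO_{\cX}|_U$ in $C^\infty\otimes A_k$ and lift the
embedding on each set. The volume forms become closed smooth $A_{k+1}$-valued
forms $\Omega_i$. On an overlap the two embeddings differ by
$t^{k+1}\zeta_{ij}$ for a smooth vector field $\zeta_{ij}$, and
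\[
 \Omega_i-\Omega_j=t^{k+1}\,d(\iota_{\zeta_{ij}}\Omega).
\]
The \v Cech coboundary of $(\iota_{\zeta_{ij}}\Omega)$ represents $\pm o$.
Therefore, in the \v Cech--de Rham complex, $\pm t^{k+1}o$ is cohomologous to
$(\Omega_i-\Omega_j)$. The latter represents the image of the class of the
volume form of $\cV$ under
$H^3(V\setminus\Sigma;A_{k+1})\to H^4_c(U;A_{k+1})$. This image is zero by
Lemma~\ref{lem:top}.

Let $\mathcal F=\Omega_Y^{\ge2}(\log\Gamma)(-\Gamma)$. The logarithmic Hodge
spectral sequence degenerates \cite{Del}, so by duality
$\HH^4(Y,\mathcal F)\to H^4_c(U;\CC)$ is injective. In the exact sequence
\[
 \HH^3(\pi^{-1}V,\mathcal F)\to\HH^4_c(U,\Omega^{\ge2})\to\HH^4(Y,\mathcal F)
\]
the class $-o$ therefore has a preimage $v$.

It remains to see that $v|_{V\setminus\Sigma}$ extends to an inessential
deformation of $V$. The obstruction to lifting a function $g$ on $B_p$ is
$\pm(v\wedge dg)/\Omega\in H^1(B_p\setminus\Sigma,\cO)$. It comes from
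$R^1\pi_*\Omega_Y^3$, which is zero by the Grauert--Riemenschneider theorem.
Since $X$ is normal, the direct image of the deformed structure sheaf is
thus a flat deformation of $V$, and the volume form extends to it. Its local
classes come from $W$. Its period is zero, because the full complex
$\Omega_Y^\bullet(\log\Gamma)(-\Gamma)$ is exact along $\Gamma$.
\end{proof}

\begin{definition}\label{def:system}
A \emph{smoothing system} for $\kappa$ on $V_Z$ is a sequence of nonempty sets
$\cS_k$ of deformations over $A_k$ with period $t\kappa$, possibly carrying
auxiliary data, such that:
\begin{enumerate}
\item every member of $\cS_k$ extends to a member of $\cS_{k+1}$;
\item $\cS_{k+1}$ is stable under adding $t^{k+1}v$ with $v$ inessential;
\item every compatible sequence of members is a formal smoothing.
\end{enumerate}
\end{definition}

\begin{corollary}\label{cor:global}
If $\kappa\in K$ and every $V_Z$ has a smoothing system for $\kappa$, then $X$
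is smoothable.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:extend} and induction give a formal smoothing of $X$.
Since $H^2(\cO_X)=0$, an ample line bundle lifts. By Grothendieck's existence
theorem we obtain a flat projective scheme over $\CC[[t]]$, and its generic
fibre is smooth. So $X$ lies in the closure of the locus of smooth threefolds
in a Hilbert scheme. A curve through $[X]$ that meets this locus gives the
smoothing.
\end{proof}

\subsection{Isolated points}

\begin{proposition}\label{prop:isolated}
Let $p$ be an isolated singular point that is not $cA$. Every admissible class
at $p$ has a smoothing system. The period of every formal smoothing at $p$ is
admissible over the field $\CC((t))$.
\end{proposition}

\begin{proof}
\emph{Complete intersections.} Only the first assertion needs proof. By
\cite[Thm.~2.1]{FL} there are inclusions of modules
\[
 W_p\subset W_p'=(R^1\pi_*\Omega^2_Y(\log\Gamma))_p\subset T^1_p,
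 \qquad W_p'/W_p=\operatorname{Gr}_F^2H^3(L_p)=H^3(L_p).
\]
So every first-order period is attained by a deformation with class in $W'_p$.
For a hypersurface singularity other than a node, $W_p'\ne T^1_p$ by
\cite[Thm.~2.2]{NS}; as $T_p^1$ is cyclic, $W'_p\subset\mathfrak m_pT_p^1$. For
the cone $\{q_1=q_2=0\}$ of degree four the same inclusion holds. Indeed,
logarithmic forms have nonnegative weight and $\Omega$ has weight one, so $W_p'$
lies in weights at least $-1$, while $T^1_p$ is generated in weight $-2$.

Let $\cS_k$ consist of the deformations with period $t\kappa$ whose first-order
class has a fixed general image in $T^1_p/\mathfrak m_pT^1_p$. Complete
intersections are unobstructed, so (1) and (2) hold. For a hypersurface the
total space is regular. In degree four we may take the image to be $(1,0)$,
with $q_2$ nondegenerate. After eliminating $t$, the total space is
$q_2+(\text{higher terms})=0$, an isolated singularity. This proves (3).

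\emph{Cones of degree at least five.} We quote the following facts from
\cite[\S\S1.2, 2 and 3]{W}. The cones over $\PP^2$ and $\mathbb F_1$ have no
smoothing. For the others, $W_p=0$ and each reduced component $\cB$ of the
local base is smooth, with smooth general fibre $M$. The derivative of the
period maps $T_0\cB$ isomorphically onto
$\cR=\ker\{H_2(L_p)\to H_2(M)\}$. The discriminant is a union of smooth
hypersurfaces $\Delta_i\subset\cB$, tangent to hyperplanes $\{\mu_i=0\}$ of
$\cR$. The admissible classes are the points of the spaces $\cR$ outside these
hyperplanes.

Take any relative volume form on the family over $\cB$, depending on a further
parameter $t$. Its period $\Pi(s,t)$ is holomorphic and vanishes for $s=0$. It
lies in $\cR$, because on a smooth fibre it is the boundary value of a class on
$M$. Moreover $\mu_i(\Pi)$ vanishes on $\Delta_i$. This is clear if
$\dim\cB=1$. In degree five, $\mu_i(\Pi)$ is a multiple of the period of the
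cycle vanishing along $\Delta_i$ \cite[Lem.~3.4]{W}. For the plane in degree
six, the simultaneous partial resolution of \cite[Prop.~3.8]{W} replaces the
vertex by three nodes with curve classes $e_i$, the $i$th of which persists over
$\Delta_i$. Stokes' theorem on the complement of these nodes shows that
$\mu_i(\Pi)$ is the period of the $i$th node.

Thus $\mu_i(\Pi)$ is a unit times an equation of $\Delta_i$. A formal arc in
$\cB$ is therefore a smoothing exactly when no $\mu_i$ vanishes on its period.
Every formal arc lies in some $\cB$, which proves the second assertion. For the
first, let $\cS_k$ consist of the deformations induced from $\cB$ with period
$t\kappa$. Property (1) is the inverse function theorem, and (2) holds because
$W_p=0$.
\end{proof}

\section{Surface models and reflections}\label{sec:surface}

In this section and the next, $Z$ is a connected component of $\Sigma$
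consisting of $cA$ points.

\subsection{The surface attached to a singular curve}
A \emph{triple} $(T,D,\omega)$ consists of a germ $T$ of a smooth surface along
$Z$, an effective divisor $D$ supported on $Z$ and the legs, and a nowhere
vanishing holomorphic $2$-form $\omega$ with coefficients in $\OO$. A
deformation of a triple deforms all three, with $D$ a relative Cartier divisor.
It is a formal smoothing if the deformation of $D$ is one.

Cover $Z$ by small neighbourhoods of the points of $P$ and by the complement
$Z^\circ$ of smaller ones. These pieces are Stein. Their overlaps are annuli, one
for each branch of $Z$, and there are no triple overlaps. A triple over a piece
has the \emph{conic model}
\[
 \{xy=f\},\qquad\Omega=\omega\wedge dx/x,
\]
where $f$ is an equation of $D$. Over $Z^\circ$ we read $xy$ as a nondegenerate
quadratic form on a rank-two bundle, whose isotropic lines are permuted by the
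monodromy of $\OO$.

The vector field $\xi=x\partial_x-y\partial_y$ is defined up to sign. The word
\emph{average} refers to its circle action. An isomorphism of conic models is
\emph{symmetric} if it preserves $\Omega$ and $\pm\xi$. Passing to invariant
functions, the fixed scheme and $\iota_\xi\Omega$, it induces an isomorphism of
triples. Conversely, over an annulus, every extension of the induced
isomorphism to higher order comes from a symmetric extension.

Let $\gamma$ be the restriction to a conic model of a holomorphic $1$-form on
the ambient space. The vector field $\theta$ with $\iota_\theta\Omega=d\gamma$
has coefficients in the Jacobian ideal; we call it \emph{Hamiltonian}. It
vanishes along the singular curve. Over an annulus, a family $\gamma_s$,
$0\le s\le1$, therefore has a time-one flow, which we call a \emph{Hamiltonian
automorphism}. Such an automorphism lifts to every extension of the conic model,
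because the forms $\gamma_s$ do.

\begin{lemma}\label{lem:ham}
A divergence-free vector field $\theta$ with zero average is Hamiltonian.
\end{lemma}

\begin{proof}
We have $L_\xi\iota_\theta\Omega=d\iota_\xi\iota_\theta\Omega
=-d(\iota_\theta\omega)$, and $\iota_\theta\omega$ is the restriction of an
ambient form. On forms with zero average, $L_\xi$ is inverted by a weighted
integral over the circle. This operation commutes with $d$ and preserves
ambient forms.
\end{proof}

\begin{proposition}\label{prop:pair}
There is a triple $(T,D,\omega)$ with the cycle $D$, the intersection numbers
and the local system of Section~\ref{sec:statement}. There is also a notion of
\emph{paired} deformations of $V_Z$ and of the triple, with these properties.
\begin{enumerate}
\item Over each piece, the first member of a pair is the conic model of the
second. In particular, one is a formal smoothing if and only if the other is.
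\item Any extension of either member from $A_k$ to $A_{k+1}$ belongs to an
extension of the pair.
\item Pairs over $A_{k+1}$ are stable under adding $t^{k+1}$ times a
first-order pair.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Local models.} Along $Z^\circ$, the threefold is locally the product of
$\CC^2/\boldsymbol\mu_n$ with a disc. Consider the vector fields that, on the
smooth local cover, vanish along the curve and act as the identity on its
conormal bundle. They form a torsor under a coherent sheaf, so one exists over
the Stein piece $Z^\circ$. Linearizing it identifies the germ with a bundle of
cones $\CC^2/\boldsymbol\mu_n$. For $n\ge3$ this is a conic model, apart from
the volume form. For $n=2$ the structure group is connected, so the bundle is
trivial by the Oka--Grauert principle, and the same is true.

Now let $g\,\omega\wedge dx/x$ be any volume form on a model. Write
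$g=g_0+\xi(h)$, where $g_0$ is the average of $g$ and $h$ has zero average. In
the coordinates
\begin{equation}\label{eq:moser}
 x'=xe^{h/g_0},\qquad y'=ye^{-h/g_0}
\end{equation}
the form becomes $g_0\,\omega\wedge dx'/x'$. So $V_Z$ is a conic model over
every piece. Every extension of a conic model over a piece is again a conic
model: the sheaf $T^1$ is a quotient of $\cO_T(D)$, the piece is Stein, and
\eqref{eq:moser} applies over $A_{k+1}$.

\emph{Gluing maps.} Over an annulus choose coordinates on both models with
$f=z^n$ and $\omega=dz\wedge dw$, using the same $w$ on the annulus. The gluing
map becomes an automorphism $\Phi$ that fixes the annulus. Conjugate it by the
scaling $(x,y,z)\mapsto(s^nx,s^ny,s^2z)$ and let $s\to0$. This joins $\Phi$,
through volume-preserving maps, to a map that is linear on the local covers
$\CC^2$.

If $n\ge3$, this linear map normalizes $\boldsymbol\mu_n$. It is therefore
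diagonal or antidiagonal, hence symmetric, with the sign prescribed by $\OO$.
If $n=2$, it is a holomorphic map from the annulus to $SO_3(\CC)$. By the Oka
principle it can be deformed into either component of the subgroup $O_2(\CC)$,
and we choose the one prescribed by $\OO$.

In both cases we have a volume-preserving isotopy $\Phi_s$ that fixes the
annulus, with $\Phi_0$ symmetric and $\Phi_1=\Phi$. Let $\Psi_s$ start at
$\Phi_0$ and follow the average of the generating vector field. Then $\Psi_s$ is
symmetric, and $\Psi_s^{-1}\Phi_s$ is generated by divergence-free fields with
zero average. By Lemma~\ref{lem:ham}, $\Phi=\Psi H$ with $\Psi$ symmetric and $H$
Hamiltonian. Gluing the local triples by the maps $\Psi$ gives $(T,D,\omega)$.
Adjunction gives $C^2=2p_a(C)-2$.

\emph{Pairs.} A pair consists of deformations of the local triples, symmetric
lifts of the maps $\Psi$, and lifts of the forms generating the maps $H$. The
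threefold is glued by $\Psi H$ and the surface by $\Psi$. Properties (1) and (3)
are immediate. Given an extension of the surface, lift $\Psi$ and $H$ to extend
the pair.

Suppose instead that an extension of the threefold is given. Write its pieces as
conic models, with gluing map $\Phi'$, and lift $H$ to $H'$. Then $\Phi'H'^{-1}$
extends the symmetric map $\Psi$. The volume-preserving extensions of $\Psi$
form an affine space on which the circle acts. The average $\Psi'$ of
$\Phi'H'^{-1}$ is symmetric, and the two differ by $t^{k+1}\theta$ with $\theta$
divergence-free of zero average. By Lemma~\ref{lem:ham} this difference can be
absorbed into the forms generating $H'$. This proves (2).
\end{proof}

\subsection{Periods on the surface}
From now on $D$ may be any effective divisor bounded by the original one.
Consider a deformation of $(T,D,\omega)$. On a ball around $p\in P$ choose an
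equation $f$ of the deformed divisor and a primitive $\eta_p$ of the deformed
form. For a branch $b$ at $p$, let $\ell_b$ be a small loop around $p$ on $b$,
and let $\mathbb T_b$ be the boundary torus of a thin tube around $\ell_b$. Put
\[
 m_b=\frac1{2\pi i}\int_{\mathbb T_b}d\log f\wedge\eta_p ,
\]
orienting $\mathbb T_b$ by a meridian followed by $\ell_b$. This does not depend
on the choices and is additive in the divisor.

The class of the deformed form in $H^2(Z;\OO\otimes A_k)$ has one coordinate
$\lambda_C$ for each $C\subset Z$ on whose normalization $\OO$ is trivial. We
call $(m,\lambda)$ the \emph{periods} of the deformation.

\begin{lemma}\label{lem:m}
\begin{enumerate}
\item[(a)] The periods satisfy
\begin{equation}\label{eq:rel}
 \sum_{b\text{ at }p}m_b=0,\qquad
 n_C\lambda_C=\sum_{b\subset C}m_b\quad\text{whenever $\lambda_C$ is defined},
\end{equation}
and $m_b=0$ if $n_b=0$.
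\item[(b)] Over $A_k$, replacing $f$ by $f+t^k\sigma$ changes $m_b$ by
$-\frac{t^k}{2\pi i}\int_{\mathbb T_b}\sigma\omega/f$. Changing the form at
order $t^k$ does not change $m_b$.
\item[(c)] At a node deformed to $zw=a$, the period $m_b$ is a unit times $a$.
\item[(d)] The paired deformation of $V_Z$ has a period. Its coordinates, as in
Section~\ref{sec:statement}, are the $m_b$ up to a universal nonzero constant.
\end{enumerate}
\end{lemma}

We suppress this constant, since admissibility is invariant under scaling.

\begin{proof}
(a) The tori at $p$ together bound the exterior of the link of all the
branches. If $n_b=0$, the integrand extends as a closed form over the tube.
Along $C\cap Z^\circ$ choose an equation $f$ and a primitive $\eta^\circ$. Then
\begin{equation}\label{eq:lambda}
 \lambda_C=\sum_{b\subset C}\int_{\ell_b}(\eta_p-\eta^\circ).
\end{equation}
The tori $\mathbb T_b$ with $b\subset C$ bound a circle bundle over
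$C\cap Z^\circ$, so the integrals of $d\log f\wedge\eta^\circ$ over them add up
to zero. This gives the second relation.

(b) Integrate by parts. The last assertion holds because $\ell_b$ bounds a
holomorphic disc.

(c) If the form is $\sum g_{ij}z^iw^j\,dz\wedge dw$, then
$m_b=\pm2\pi i\sum_jg_{jj}a^{j+1}/(j+1)$.

(d) Let $Q$ be the conic model over a ball $B$, and regard $D_\red$ as the curve
$\{x=y=0\}$ in $Q$. Its complement is covered by $\{x\ne0\}$ and $\{y\ne0\}$,
each isomorphic to $B\times\CC^*$. The Mayer--Vietoris sequence gives
\[
 H^3(Q\setminus D)=H^2\bigl((B\setminus D)\times\CC^*\bigr)
 =H^2(B\setminus D)\oplus H^1(B\setminus D).
\]
The Gysin residue map to $H^0(D\setminus p)$ kills the first summand and is
injective on the second. So $H_2(L_p)=H^3(Q\setminus p)=H^2(B\setminus D)$, and
the tori identify this space with $\{\sum m_b=0\}$. On the two open sets
$\Omega$ has the primitives $\eta_p\wedge dx/x$ and $-\eta_p\wedge dy/y$. Their
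difference $\eta_p\wedge d\log f$ lies in the first summand.

To compare coordinates, take an arc in $\partial B$ from $\ell_b$ to
$\ell_{b'}$. The locus $|x|=|y|$ over it is a sphere in $L_p$, which corresponds
to the Poincar\'e dual of the arc. With suitable orientations, the arc meets
$\mathbb T_c$ with multiplicity $\delta_{cb}-\delta_{cb'}$. The sphere meets
$n_cG_c$ with the same multiplicity, since $x$ has winding number $\pm1$ at its
poles.
\end{proof}

Call a first-order deformation of $(T,\omega)$ together with every curve
$C\subset Z$ and every leg \emph{componentwise} if all its periods vanish and
each branch has an equation $f_b+tg_b$, with $g_b(p)=0$ when the branch is
singular. It induces a deformation of every divisor supported on these curves.

\begin{lemma}\label{lem:comp}
A deformation of the triple that is paired with an inessential deformation of
$V_Z$ is induced by a componentwise deformation.
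\end{lemma}

\begin{proof}
Near a point $p\in Z$ write the deformation as $xy=f+t\sigma$. For the cover by
$\{x\ne0\}$ and $\{y\ne0\}$, its \v Cech cocycle is the $2$-form
$\pm\sigma\omega/f$.

Let $\widetilde B\to B$ be an embedded resolution of $D$, and let
$\widetilde Q=\{xy=f\}\subset\CC^2\times\widetilde B$. Since $\dim\Sigma\le1$,
the complex $R\pi_*\Omega_Y^2(\log\Gamma)(-\Gamma)$ is the Du Bois complex
$\underline\Omega_X^2$. This complex is functorial, and for a locally toric
variety such as $\widetilde Q$ it has no higher cohomology sheaves
\cite[Exp.~V]{GNPP}. So the pullback of a class in $W_p$ vanishes near every
point of $\widetilde Q$ over $p$. Averaging a trivialization of the cocycle, we
find locally on $\widetilde B$ that
\[
 \sigma\omega/f=(\alpha+\beta\wedge dx/x)-(\alpha'+\beta'\wedge dy/y),
\]
with $\alpha,\alpha',\beta,\beta'$ holomorphic forms on $\widetilde B$. The
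coefficient of $dx/x$ gives $\beta'=-\beta$, so
$\sigma\omega/f=\alpha-\alpha'+\beta\wedge d\log f$.

Hence $\sigma\omega/f$ has simple poles, and its residue is holomorphic on the
normalization of each branch. Such a residue is that of $n_bg_b\omega/f_b$ for
some $g_b$ in the conductor of the branch. Therefore
$\sigma/f-\sum_bn_bg_b/f_b$ is holomorphic, and the deformed divisor is
$\prod_b(f_b+tg_b)^{n_b}$. The deformed branches are uniquely determined, so
they patch. Their periods vanish by Lemma~\ref{lem:m}(a),(b).
\end{proof}

We define a smoothing system for $(D,m,\lambda)$ as in
Definition~\ref{def:system}, using deformations of the triple with periods
$t(m,\lambda)$, and componentwise in place of inessential deformations. By
Proposition~\ref{prop:pair} and Lemmas~\ref{lem:m} and~\ref{lem:comp}, such a
system for the original $D$ gives a smoothing system on $V_Z$.

\subsection{Reflections as flops}
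Let $C\subset Z$ be a smooth rational curve with $D\cdot C=-d<0$, and put
$D^+=D-dC$. The germ $N$ of $T$ along $C$ is the minimal resolution of an $A_1$
point. Let $\cN$ and $\cN^+$ be the two small resolutions of $xy=z^2-s^2$. We
use the following standard facts; see \cite{BW}. Each of $\cN,\cN^+$, as a
family over the $s$-line, is a semiuniversal deformation of $N$. For any
relative volume form, $\lambda_C$ is a unit times $s$. The flop between them
changes the sign of the degree of a line bundle, and of the class of $C$ in the
nearby fibres. In particular, $C$ lifts to a deformation if $\lambda_C=0$, and
the lift is unique.

Call deformations of $(T,D,\omega)$ and $(T,D^+,\omega)$ \emph{reflections} of
each other if they are identified over $T\setminus C$ and have opposite periods
$\lambda_C$.

\begin{proposition}\label{prop:flop}
\begin{enumerate}
\item[(a)] A reflection is unique if it exists. If $D^+\ge0$, every deformation
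of $(T,D^+,\omega)$ has one.
\item[(b)] If $(T,D,\omega)$ has a formal deformation with $\lambda_C\ne0$, then
$D^+\ge0$ and this deformation has a reflection. One of the two is a formal
smoothing if and only if the other is.
\item[(c)] The periods $m,m^+$ are related by the formula in \textup{(R)}, and
$\lambda^+_{C'}=\lambda_{C'}+\sum_{b\subset C'}(b\cdot C)\lambda_C$ for
$C'\ne C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We prove uniqueness by induction on the order. Two extensions of $N$ with
the same $\lambda_C$ are isomorphic. A given isomorphism off $C$ differs from
this one by a vector field on $N\setminus C$, and every such field extends to
$N$. The forms then agree. The divisors differ by a section of their normal
sheaf supported on $C$. Such a section vanishes, because $\cO_{nC}(nC)$ is
filtered by the negative line bundles $\cO_C(jC)$, $1\le j\le n$.

For existence, realize the given deformation near $C$ as the subspace
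$\{s=s(t),\ t^{k+1}=0\}$ of $\cN^+\times\Delta$, where $\Delta$ is the $t$-disc.
Since $H^1(N,\cO)=0$ and $D^+\cdot C=d$, the divisor is cut out by a section of
the line bundle $\cO(d)$. Since also $H^1(N,\cO(d))=0$, this section and the
form extend to the germ of $\cN^+\times\Delta$ along $C$. Carry them across the
flop, and restrict to the corresponding subspace of $\cN\times\Delta$. The
central divisor agrees with $D^+$ off $C$ and has degree $-d$ on $C$, so it is
$D$. Glue this to the given deformation off $C$.

(b) After a formal change of parameter we have $s=t^e$. The pullbacks $\cN_e$
and $\cN_e^+$ are small resolutions of $xy=z^2-t^{2e}$. The first higher direct
image of $\cO(-d)$ from $\cN_e$ has finite length, so a fixed power of $t$ kills
it. Our section of $\cO(-d)$ modulo $t^{k+1}$ lifts to all higher orders, and
therefore lifts to $\cN_e$. Carrying the lift across the flop gives a section of
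$\cO(d)$ with central divisor $D^+$. So $D^+\geq0$, and we obtain reflections at
all orders. They are compatible by (a).

The lifts converge $t$-adically. Their limit defines a divisor on the spectrum
of the complete local ring of $xy=z^2-t^{2e}$. Both small resolutions are
isomorphisms where $t\ne0$. So each deformation is a formal smoothing along $C$
exactly when this divisor is regular where $t\ne0$.

(c) Near $p\in C$ and off $C$, the form $\eta_p^+-\eta_p$ is closed. We claim
that its integral over a meridian of $C$ is $\lambda_C$. By the construction in
(a) it suffices to check this on the fibres $s\ne0$ of a convergent family.
There the meridian bounds a disc $\delta$ transverse to $C$ in one model and a
disc $\delta^+$ in the other. We have $\delta\cdot C=1$ and
$\delta^+\cdot C=-1$. Since $C^2=-2$, the sphere $\delta^+-\delta$ has class
$C$, which proves the claim. The loop $\ell_b$ winds $(b\cdot C)$ times around
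$C$. The formulas now follow from the definition of $m_b$ and from
\eqref{eq:lambda}.
\end{proof}

\begin{lemma}\label{lem:split}
If a formal smoothing is a sum $\cD_1+\cD_2$ of relative divisors and $D_1$ is
compact, then $D_1\cdot D_2=0$.
\end{lemma}

\begin{proof}
The formal curve $\cD_1$ is projective over $\CC[[t]]$. The equation of $\cD_2$
cannot vanish at a point of its generic fibre, since the sum would be singular
there. So $\cO(\cD_2)$ has degree zero on $\cD_1$.
\end{proof}

\section{Nef divisors}\label{sec:nef}

In this section $D$ is nef. Adjunction gives $\cO_D(D)\cong\omega_D\otimes\OO$.
An effective divisor is \emph{$1$-connected} if $D_1\cdot D_2\ge1$ for each
decomposition into two nonzero effective parts.

\subsection{Connectedness and lifting}

\begin{lemma}\label{lem:conn}
Each connected component of $D$ is either $1$-connected or of the form $rE$,
with $E$ an elliptic cycle and $r\ge2$.
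\end{lemma}

\begin{proof}
Assume $D$ connected. Write $D=\sum n_uC_u$, including the legs, and let
$D_1=\sum\tau_un_uC_u$ with $0\le\tau_u\le1$. As in \cite{Kac}, expansion gives
\[
 D_1\cdot(D-D_1)=\sum_un_u\tau_u(1-\tau_u)(D\cdot C_u)
 +\sum_{u<v}n_un_v(\tau_u-\tau_v)^2(C_u\cdot C_v).
\]
Legs have $\tau_u\in\{0,1\}$ and do not enter the first sum. All terms are
nonnegative. If they vanish and $0\ne D_1\ne D$, then $\tau$ is a constant in
$(0,1)$. So $D$ is compact and imprimitive, and $D\cdot C_u=0$ for all $u$.
\end{proof}

Elliptic cycles are the configurations of Kodaira's list. They are
$1$-connected and have $\omega_E\cong\cO_E$, so $\cO_E(E)\cong\cO_E\otimes\OO$.
A twisted one is not simply connected, so it is a smooth curve of genus one or a
reduced nodal cycle of rational curves.

We use duality as in \cite[Thm.~1.1 and Lem.~2.4]{CFHR}. Let $L$ be a line
bundle on $D$, and let $I$ be $\cO_D$ or the ideal of a point. Then $H^1(IL)$ is
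dual to the space of homomorphisms $IL\to\omega_D$ with compact support. A
nonzero homomorphism induces an injection
\begin{equation}\label{eq:adj}
 I\cdot L|_{D_1}\hookrightarrow\omega_{D_1}
\end{equation}
with finite cokernel on its scheme-theoretic support $D_1\le D$. To reduce to
the projective case of that paper, complete each leg to a compact curve and give
$L$ large degree there.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item[(a)] A deformation of $(T,\omega)$ extends to the next order with any
prescribed lift of $\lambda$.
\item[(b)] Given such an extension, a deformation of a $1$-connected divisor $D$
extends unless $D$ is compact, $\OO|_D$ is trivial and
$\sum n_C\lambda_C\ne0$. This holds over any Artin base.
\item[(c)] If a lift of $m$ satisfies \eqref{eq:rel} and \textup{(T0)}, then $D$
extends with these periods.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Symplectic vector fields form the sheaf $(\cO_T/\CC)\otimes\OO$. Coherent
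sheaves on the germ have no $H^2$, and $H^3(Z;\OO)=0$. So this sheaf has
$H^2=0$, and its $H^1$ maps onto $H^2(Z;\OO\otimes\CC)$.

(b) The obstruction lies in $H^1(\cO_D(D))$. If this group is nonzero,
\eqref{eq:adj} gives $D_1\cdot(D-D_1)\le0$. So $D_1=D$ is compact, $\OO|_D$ is
trivial, and the group is $H^1(\omega_D)=\CC$. Extend the divisor over each
piece. The trace of the obstruction is the sum of the periods of the
differences over the annuli. By Lemma~\ref{lem:m}(b) and the proof of
Lemma~\ref{lem:m}(a), it is a constant multiple of $\sum n_C\lambda_C$.

(c) The relations \eqref{eq:rel} make this sum zero, so an extension exists. Its
periods differ from the required ones by $t^{k+1}\mu$, where $\mu$ solves
\eqref{eq:rel} with $\lambda=0$. By the residue theorem there is an
$\OO$-valued form on the normalization of $D_\red$ with at most simple poles
over $P$ and with periods $\mu_b$. Its residues add up to zero at each point, so
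it is a section of $\omega_{D_\red}\otimes\OO\subset\cO_D(D)$. Correct the
extension by this section.
\end{proof}

We call the sections used in (c) \emph{logarithmic}. They lie in the dualizing
sheaf of the seminormalization of $D_\red$. At a singular point $x$ of $D$ other
than a node, this is a proper submodule of the cyclic module $\omega_{D,x}$.
Hence logarithmic sections vanish at $x$.

\subsection{Base points}
Let $\Lambda\subset H^0(\cO_D(D))$ be the space of sections $\sigma$ with
$\int_{\mathbb T_b}\sigma\omega/f=0$ for every branch $b$.

\begin{lemma}\label{lem:base}
Let $D$ be $1$-connected, and let $x\in\Sing D$ be a base point of $\Lambda$
that is not a node. Then $D$ has a tail $rE+R$ such that $x$ is a smooth point
of $E$ and $\cO_E(D)\cong\cO_E(x)$. Each tail contains at most one such point.
\end{lemma}

\begin{proof}
Every section is the sum of an element of $\Lambda$ and a logarithmic section,
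so $x$ is a base point of $\cO_D(D)$. By duality there is a homomorphism
$\varphi\colon\mathfrak m_x\cO_D(D)\to\omega_D$ with compact support $D_1\ni x$
that does not extend across $x$.

We may assume $D_1\ne D$. Indeed, suppose $D$ is compact. Since $x$ is singular,
$\varphi$ is a section of $\mathcal End(\mathfrak m_x)\otimes\OO$. This
endomorphism ring is local at $x$, because the maximal ideal of a plane curve
decomposes only at a node. Its spectrum is therefore connected. So $\varphi$ is
nilpotent, after subtracting a constant if $\OO|_D$ is trivial. A nilpotent
$\varphi$ is not injective on $D$, and hence $D_1\ne D$.

Put $D_2=D-D_1$. Euler characteristics in \eqref{eq:adj} give
$D_1\cdot D_2\le1$. So equality holds and \eqref{eq:adj} is an isomorphism. Thus
$x$ is a smooth point of $D_1$, and
\begin{equation}\label{eq:iso}
 \cO_{D_1}(D_2)\cong\cO_{D_1}(x)\otimes\OO.
\end{equation}
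As $D$ is singular at $x$, we have $x\in D_2$. As $x$ is not a node, the common
part $M=\min(D_1,D_2)$ is nonzero. Now
\[
 1\le M\cdot(D-M)=1-(D_1-M)\cdot(D_2-M)\le1 .
\]
So $M\cdot D=1+M^2$. Since $D$ is nef and $M^2$ is even, $M^2\ge0$ and
$D\ne2M$. Then $0<2M\cdot(D-2M)=2-2M^2$ gives $M^2=0$ and $M\cdot D=1$.

Choose $0<E\le M$ minimal with $E^2\ge0$. If $E\cdot C<0$ for a component $C$,
then $C^2=-2$ and $(E-C)^2\ge E^2$, contrary to minimality. So $E$ is nef. From
$E\cdot D\le1$ and $0<2E\cdot(D-2E)$ we get $E^2=0$ and $E\cdot D=1$. Hence $E$
is an elliptic cycle. It meets just one other branch $R$ of $D$, and $n_R=1$,
$R\cdot E=1$.

If $R$ belonged to $D_1$, then $(D_2-E)\cdot(D_1+E)=0$, so $D_2=E$. The component
of $D_1$ through $x$ would then lie in $E$ and have intersection number zero
with $D_2$, contradicting \eqref{eq:iso}. So $R$ belongs to $D_2$, and the same
computation gives $D_1=E$. Now \eqref{eq:iso} says that
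$\cO_E(D)\cong\cO_E(x)$.

Let $C_x$ and $C_R$ be the components of $E$ through $x$ and through $R\cap E$.
Both have multiplicity one in $E$. The part $D_E$ of $D$ supported on $E$
satisfies $D_E\cdot C=\delta_{C,C_x}-\delta_{C,C_R}$ for $C\subset E$. Distinct
simple components of a Kodaira fibre define distinct elements of its
discriminant group, so $C_x=C_R$. Hence $D_E=rE$, with $r\ge2$.

Finally, on any tail \eqref{eq:adj} gives $H^1(\cO_E(D))=0$, so
$h^0(\cO_E(D))=1$. The point $x$ is the zero of the unique section.
\end{proof}

\subsection{Smoothing a nef divisor}

\begin{proposition}\label{prop:nefsuff}
If $D$ is nef and $(m,\lambda)$ satisfies \eqref{eq:rel} and
\textup{(T0)--(T3)}, then $(D,m,\lambda)$ has a smoothing system.
\end{proposition}

\begin{proof}
At each order we first extend $(T,\omega)$ by Lemma~\ref{lem:lift}(a), and then
treat the connected components of $D$ separately. So assume $D$ connected.

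\emph{A first-order test.} Write a deformation locally as
$F=f+t\sigma+O(t^2)$. The functions $\sigma$ define a section of $\cO(D)$ on the
reduced singular locus of $D$. We claim that $F$ is a formal smoothing at
$x\in\Sing D$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\sigma(x)\ne0$.
\item[(ii)] $f=z^n$ and $\partial_w\sigma(x)\ne0$.
\item[(iii)] $f=wz^r$, $\partial_w\sigma(x)\ne0$, and $\sigma(z,0)$ has order
less than $r$.
\end{enumerate}
Otherwise $F$ and all its partial derivatives vanish along a formal arc through
$x$ on which $t\ne0$. From $\partial_tF=0$ we get $\sigma=O(t)$ along the arc,
which excludes (i). The equation $\partial_wF=0$ excludes (ii). In case (iii) it
shows that $z^r$ and $t$ have the same order. Then $F=0$ gives $w=O(t)$, so
$\sigma(z,0)=O(t)$. This contradicts (iii), and the claim follows.

A componentwise deformation changes $\sigma$ by $\sum n_bg_bf/f_b$. This
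vanishes on $\Sing D$, and in case (iii) it lies in $(w,z^r)$. So it preserves
(i)--(iii).

\emph{The $1$-connected case.} By Lemma~\ref{lem:lift}(c) it suffices to find
one first-order deformation with periods $t(m,\lambda)$ that passes the test
everywhere. We then let $\cS_k$ consist of all deformations with these periods
that pass it.

Take any first-order deformation with these periods, and add a general element
of $\Lambda$. At nodes, (i) holds by (T1) and Lemma~\ref{lem:m}(c). Away from
nodes and base points, (i) or (ii) holds by Bertini's theorem. By
Lemma~\ref{lem:base} finitely many points $x$ remain, each on a tail $rE+R$.
There $\sigma|_{C_x}$ is a nonzero section of a line bundle of degree one, so it
vanishes at most simply. Thus (i) or (ii) holds unless $x=R\cap E$.

If $x=R\cap E$, then $f=wz^r$ near $x$, and $\OO^{\otimes r}|_E$ is trivial. For
(iii) we need $\sigma\notin(w,z^r)$. If $E$ is untwisted or $r=2$, this follows
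from (T2) and Lemma~\ref{lem:m}(b). Otherwise $E$ is twisted and $r\ge4$. Put
$D'=D-(r-3)E$. It is nef: the only intersection number that changes is that with
the curve containing $R$, and if this curve is compact the new number is at
least $3-2$. So $D'$ is $1$-connected, with the twisted tail $3E+R$. Since $3$
is odd, Lemma~\ref{lem:base} gives a section of $\cO_{D'}(D')$ with zero periods
that does not vanish at $x$. Its image in $\Lambda$ is locally $z^{r-3}$ times a
unit. So the general $\sigma$ is not in $(w,z^r)$.

\emph{The case $D=rE$.} Choose a first-order deformation $\cE$ of $E$ with
periods $t(m/r,\lambda)$. Suppose $E$ is untwisted, and let $\sigma_0$ be a
nowhere vanishing section of $\cO_E(E)$. Choose distinct constants
$c_1,\dots,c_r$ with sum zero and large absolute values. The deformations
$\cE+tc_i\sigma_0$ satisfy (i) on $\Sing E$. By Lemma~\ref{lem:lift}(c) we can
extend each to all orders with periods linear in $t$. Any two have local
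equations that differ by $t$ times a unit, so they are disjoint where $t\ne0$.
Their sums form a smoothing system, since a componentwise deformation changes
all of them in the same way.

Suppose $E$ is twisted. Make the same construction on the double cover defined
by $\OO$. The section $\sigma_0$ is anti-invariant, because
$H^0(\cO_E(E))=0$. Take the constants in pairs $\pm c$, extend one member of each
pair, and use its image under the covering involution for the other. Each pair
descends to a deformation of $2E$. If $r$ is odd, add an extension of $\cE$
itself, which satisfies (i) by (T3). The periods of the sum are $t(m,\lambda)$.
Indeed, $\lambda$ determines $m$ here, since a nonzero solution of
\eqref{eq:rel} with $\lambda=0$ would give a nonzero logarithmic section of
$\cO_E(E)$.
\end{proof}

\begin{proposition}\label{prop:nefnec}
The periods of a formal smoothing $\cD$ of a nef divisor satisfy
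\textup{(T0)--(T3)} over $\CC((t))$.
\end{proposition}

\begin{proof}
Conditions (T0) and (T1) follow from Lemma~\ref{lem:m}(a),(c).

Suppose $rE+R$ is an untwisted tail with $m_R=0$. Adding the relations
\eqref{eq:rel} over $E$ shows that $\lambda$ vanishes on the class of $E$. By
Lemma~\ref{lem:lift}(b), $E$ has a deformation $\cE$ over $\CC[[t,c]]$ inside
the deformed surface, whose derivative in $c$ is a nowhere vanishing section of
$\cO_E(E)$. Since $h^0(\cO_E(D))=1$ and $h^1(\cO_E(D))=0$, the sections of
$\cO_{\cE}(\cD)$ form a free module of rank one. So the equation of $\cD$
restricts to $g(t,c)$ times a generator.

We have $g(0,0)=0$, because $E\le D$. We have $g(0,c)\ne0$, because $E$ moves out
of $D$ as $c$ varies. After a finite base change there is therefore a root $c(t)$
of $g$ with $c(0)=0$. For this value $\cE\le\cD$. As $E\cdot(D-E)=1$, this
contradicts Lemma~\ref{lem:split}.

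Suppose the tail is twisted and $r=2$. Choose a circle in $E\setminus P$ that is
dual modulo two to $\OO|_E$. Along an annulus around it, choose coordinates in
which the deformed form is $dz\wedge dw$. After Weierstrass preparation and a
translation of $z$, the divisor is $z^2=a(w,t)$. Cut the germ along $E$ at this
annulus, and reglue by $z\mapsto-z$. We obtain a formal smoothing of an
untwisted tail with the same $m_R$. So $m_R\ne0$, and (T2) is proved.

Finally, let a connected component of $D$ be $rE$, with $E$ twisted and $r$ odd.
By Lemma~\ref{lem:lift}(b), $E$ has a formal deformation $\cE$. The bundle
$\cO_E(D)\cong\cO_E\otimes\OO$ has no sections, so the equation of $\cD$
vanishes on $\cE$ to every order. Thus $\cE\le\cD$, and $\cE$ is a formal
smoothing. Its periods at the nodes are therefore nonzero. As $\lambda$
determines $m$, the periods of $\cD$ are $r$ times those of $\cE$. This proves
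(T3).
\end{proof}

\section{The smoothing criterion}\label{sec:proof}

\subsection{Proof of the theorems}

\begin{proposition}\label{prop:cA}
Let $Z$ be a connected component of $\Sigma$ consisting of $cA$ points. Every
class admissible at $Z$ has a smoothing system on $V_Z$. The period of every
formal smoothing of $V_Z$ is admissible over $\CC((t))$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:pair} and Lemmas~\ref{lem:m} and~\ref{lem:comp}, we may
work with the triple.

\emph{Sufficiency.} Define $\lambda$ from $m$ by \eqref{eq:rel}. Along the given
sequence of moves, change $\lambda$ as in Proposition~\ref{prop:flop} under (R),
and leave it unchanged under (S). This preserves \eqref{eq:rel}. The only case
needing a computation is the reflected curve, for which
\[
 \sum_{b\subset C}m_b^+=n_C\lambda_C-(D\cdot C+2n_C)\lambda_C
 =n_C^+(-\lambda_C).
\]
The last pair has a smoothing system by Proposition~\ref{prop:nefsuff}. We now
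undo the moves one at a time.

For (R), take the reflections of the members of the system for $D^+$. By
Proposition~\ref{prop:flop} they exist, are compatible with extension, have
periods $t(m,\lambda)$, and give formal smoothings. A componentwise deformation
induces deformations of $D$ and $D^+$ that are reflections of each other. So the
new system is again stable under componentwise deformations.

For (S), we have $\lambda_C=0$, so $C$ has a unique deformation $\cC$ in each
member. Its periods $m_b$ vanish, since it has one branch at each point. Take the
sums $\cD^+ +\cC$. Since $D^+\cdot C=0$, the equation of a formal smoothing
$\cD^+$ restricts on $\cC$ to an element of $\CC[[t]]$. If this element were
zero, we would have $\cC\le\cD^+$ with $C\cdot(D^+-C)=2$, contrary to
Lemma~\ref{lem:split}. So $\cD^+$ and $\cC$ are disjoint where $t\ne0$, and their
sum is a formal smoothing.

\emph{Necessity.} Let $\cD$ be a formal smoothing, and use induction on
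$\sum n_C$. If $D$ is nef, apply Proposition~\ref{prop:nefnec}. Otherwise choose
$C$ with $D\cdot C<0$. If $\lambda_C\ne0$, Proposition~\ref{prop:flop} shows
that (R) is allowed and that $m^+$ is the period of a formal smoothing of $D^+$.
If $\lambda_C=0$, then $C$ deforms to $\cC$, and $\cC\le\cD$ because the degree
is negative. Lemma~\ref{lem:split} gives $D\cdot C=-2$. So (S) is allowed, and
$\cD-\cC$ is a formal smoothing with the same periods.
\end{proof}

The curve $C$ in the last paragraph was arbitrary. Applying the argument to a
smoothing with period $tm$ shows that the outcome of the test does not depend on
the order of the moves.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:local}]
Suppose $X$ has a smoothing. Since $H^1(\cO_X)=0$, the volume form lifts to all
orders. So $V$ has a formal smoothing, and by Lemma~\ref{lem:top} its period lies
in $K\otimes\CC[[t]]$.

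Suppose $V$ has such a formal smoothing. By Propositions~\ref{prop:isolated}
and~\ref{prop:cA}, its period is admissible over $\CC((t))$ at every component.
Fix the sequences of moves and the branches at the cones. Admissibility is then a
finite system of rational linear equations and inequations on $K$. It has a
solution over $\CC((t))$, hence one over $\QQ$.

Finally, suppose $\kappa\in K$ is admissible at every component. The same two
propositions give smoothing systems, and $X$ is smoothable by
Corollary~\ref{cor:global}. The $\QQ$-factorial case follows from the
description of $K$ after Lemma~\ref{lem:top}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curve}]
Here $D$ is $nC$ together with $N$ transverse legs, and $D\cdot C=n(2g-2)+N$. If
this is nonnegative, the only possible condition is (T2), which occurs for $g=1$
and $N=1$.

Let $g=0$ and $N<2n$. Reflection requires $\lambda\ne0$ and $N\ge n$. It gives a
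nef divisor in which $C$ has multiplicity $N-n$ and coordinates $m_i-\lambda$.
Apply (T0) if $N=n$ and (T1) if $N=n+1$; for larger $N$ there is no further
condition. Subtraction requires $\lambda=0$ and $N=2n-2$. It gives a nef divisor
in which $C$ has multiplicity $n-1$, and (T1) applies only if $n=2$.
\end{proof}

\subsection{An example}\label{sec:example}
Let $\mathcal P$ be the $\PP^3$-bundle over $\PP^1$ with base coordinates
$u_0,u_1$ of bidegree $(1,0)$, and fibre coordinates $s,x,y,z$ of bidegrees
$(0,1)$, $(-1,1)$, $(-2,1)$, $(-2,1)$. Its anticanonical class is $(-3,4)$. Let
$X$ be the anticanonical hypersurface
\[
 s^2xy+\sum_{i+j+k\in\{3,4\}}a_{ijk}(u)\,s^{4-i-j-k}x^iy^jz^k=0,
\]
where $a_{ijk}$ is a general form of degree $i+2j+2k-3$.

The linear system spanned by these terms has base locus $C=\{x=y=z=0\}$, so $X$
is smooth off $C$. Along $C$, eliminating $x$ and $y$ leaves
$f=z^3(a_{003}(u)+O(z))$ up to sign, and $a_{003}$ has three simple zeros. So
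$g=0$ and $n=N=3$.

The linear system maps $\mathcal P\setminus C$ injectively, so it identifies it
with an open subset of the normalization of the closure of its image. For a
general member of an ample base-point-free system on a normal projective
fourfold, restriction of class groups is an isomorphism \cite[Thm.~1]{RS}. Hence
every Weil divisor class on $X$ comes from $\mathcal P$, and $X$ is factorial.
By Corollary~\ref{cor:curve}, $X$ is smoothable.

A general member of $|-K_{\mathcal P}|$ is also singular along $C$. After a
linear change of $y,z$, its quadratic part is $xy+l_1y^2+l_2yz+l_3z^2$ with
$l_i$ linear in $u$. So it has $n=2$ and $N=1$, and it is not smoothable. The
deformation space of $X$ therefore has a component with smooth fibres and
another with none.

\end{document}
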